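\documentclass{amsart}

\usepackage{amssymb,amsmath,amsfonts,amsthm}

\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}{Definition}[section]

\newcommand{\half}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\set}[1]{\left\{ #1 \right\}}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\SLE}{SLE}

\begin{document}

\title[Loewner Equations Driven by Semimartingales]{Curves Generated by Semimartingales and Loewner Equations in Multiply Connected Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
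Loewner equations in multiply connected domains lead to driving processes whose diffusivity is random and changes with time. We show that the Loewner chain driven by a continuous semimartingale with locally bounded diffusivity and drift of finite energy is generated by a curve, unless the diffusivity oscillates across the whole interval $[4,8]$ in arbitrarily short times. This interval is sharp: there is a martingale whose diffusivity takes only the values $4$ and $8$ and whose chain is almost surely not generated by a curve. As an application, every stochastic Komatu-Loewner evolution with continuous coefficients is generated by a curve up to its lifetime, which settles a question left open by Chen and Fukushima. The proof uses only It\^o's formula and classical estimates for conformal maps, and it includes the case of $\SLE_8$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation and Results}

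Schramm \cite{Sch} defined $\SLE_\kappa$ by solving the Loewner equation
\begin{equation}\label{LE}
\dot g_t(z)=\frac{2}{g_t(z)-U_t},\qquad g_0(z)=z,
\end{equation}
in the upper half-plane $\half$ with $U_t=\sqrt{\kappa}B_t$, where $B_t$ is a standard Brownian motion. For any continuous $U$, the solution is a conformal map from a domain $H_t\subset\half$ onto $\half$. We say that the \emph{Loewner chain} $(g_t)$ is \emph{generated by a curve} if there is a continuous path $\gamma$ in $\overline{\half}$ such that $H_t$ is the unbounded component of $\half\setminus\gamma[0,t]$ for every $t$. This can fail even when $U$ is H\"older continuous of order $1/2$ \cite{MR}. Rohde and Schramm \cite{RS} proved that it holds for $\SLE_\kappa$ when $\kappa\neq8$. Lawler, Schramm, and Werner \cite{LSW} obtained the case $\kappa=8$ from the scaling limit of the uniform spanning tree, and Ambrosio and Miller \cite{AM} later gave a proof based on the Gaussian free field.

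In a multiply connected domain, conformal invariance and the domain Markov property no longer force the driving function to be a Brownian motion. Following a proposal of Lawler \cite{Law06}, Drenning \cite{Dre} used excursion reflected Brownian motion (ERBM) to derive the Loewner equation
\begin{equation}\label{KL}
\dot h_t(z)=-2\,\mathcal H^{ER}_{D_t}\bigl(h_t(z),\tilde U_t\bigr),\qquad h_0(z)=z,
\end{equation}
for a simple curve growing in a \emph{chordal standard domain} $D$, that is, $\half$ with finitely many horizontal slits removed. Here $D_t$ is the image of $h_t$, which is again a chordal standard domain, and $\mathcal H^{ER}$ is the complex Poisson kernel for ERBM. See also \cite{CFR}. The question motivating \cite{Dre} goes in the other direction: which random driving functions give a solution that is generated by a curve?

Bauer and Friedrich \cite{BF} and Chen and Fukushima \cite{CF} identified the natural candidates. They are the solutions of
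\begin{equation}\label{SKLE}
d\tilde U_t=\alpha(\tilde U_t,D_t)\,dB_t+\mu(\tilde U_t,D_t)\,dt,
\end{equation}
and the resulting processes are called \emph{stochastic Komatu-Loewner evolutions}. Chen and Fukushima constructed them for locally Lipschitz coefficients and left open whether they are generated by curves. When $\alpha$ is a positive constant, the question reduces to the one for $\SLE$ by absolute continuity \cite{CFS,Mur}. In general there is no such reduction, and one has to understand \eqref{LE} for a semimartingale $U$ whose \emph{diffusivity} $\kappa_t=d\langle U\rangle_t/dt$ depends on the past.

This problem was taken up by Friz and Shekhar \cite{FS}. The strongest result we know of is due to Margarint, Shekhar, and Yuan \cite{MSY}. They proved that the curve exists if $\kappa_t$ stays in a compact subset of $[0,8)$ or in a compact subset of $(8,\infty)$, and they deduced the corresponding cases of the question of Chen and Fukushima. These arguments, like that of \cite{RS}, produce a H\"older continuous curve. They cannot work at $\kappa=8$, where the modulus of continuity is logarithmic \cite{KMS}. The two proofs for $\SLE_8$ mentioned above depend on exact couplings, which are not available when $\kappa_t$ varies.

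We show that $\kappa_t$ may cross $8$ in an arbitrary way, and that the real obstruction is the interval $[4,8]$. We work on a filtered probability space satisfying the usual conditions.

\begin{definition}\label{admissible}
A process $U$ is \emph{admissible} if
\[U_t=M_t+\int_0^t\beta_s\,ds,\qquad \langle M\rangle_t=\int_0^t\kappa_s\,ds,\]
where $M$ is a continuous local martingale with $M_0=0$, the processes $\kappa$ and $\beta$ are progressively measurable, and almost surely $\kappa$ is locally bounded and $\int_0^t\beta_s^2\,ds<\infty$ for all $t$. A time $t$ is \emph{critical} if
\[\liminf\kappa_s\le4\qquad\text{and}\qquad\limsup\kappa_s\ge8\]
both hold as $s\uparrow t$, or both hold as $s\downarrow t$.
\end{definition}

\begin{theorem}\label{MainThm}
If $U$ is admissible and almost surely has no critical time, then the Loewner chain driven by $U$ is almost surely generated by a curve.
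\end{theorem}

The theorem applies to every continuous or c\`adl\`ag diffusivity, with no restriction on its values. It also applies to every diffusivity, however rough, that stays in a compact subset of $(4,\infty)$. On the other hand, a single critical time can destroy the curve.

\begin{theorem}\label{SharpThm}
Let $0\le a\le4$ and $8\le b<\infty$. There is a continuous martingale $U$ with $\kappa_t\in\set{a,b}$ for all $t$, and with exactly one critical time, whose Loewner chain is almost surely not generated by a curve.
\end{theorem}

Together, the two theorems give a dichotomy for any nonempty compact set $\Lambda\subset[0,\infty)$. Every continuous martingale with diffusivity in $\Lambda$ generates a curve if and only if
\[\min\Lambda>4\qquad\text{or}\qquad\max\Lambda<8.\]
Our last result answers the question in multiply connected domains.

\begin{theorem}\label{KLThm}
Let $\alpha$ be continuous and let $\mu$ be measurable and locally bounded. In any chordal standard domain, the hulls of any solution of \eqref{KL} and \eqref{SKLE} are almost surely generated by a curve on $[0,\zeta)$, where $\zeta$ is the lifetime of the solution. The same holds if \eqref{KL} is driven by any admissible process without critical times.
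\end{theorem}

We make no claim about a limit of the curve at the time $\zeta$, and our method does not give a modulus of continuity.

\subsection{Outline of the Paper}

Section \ref{sectBG} sets notation and collects standard estimates. It also recalls that the curve exists if the hyperbolic geodesic from $\infty$ to the tip converges uniformly in time.

Section \ref{sectFlow} contains all the probabilistic estimates needed for Theorem \ref{MainThm}. The case of diffusivity below $8$ is known, and we include a short proof. The new ingredient is a supermartingale for a pair of interior points, which exists when the diffusivity stays above $4$. It says nothing about the geodesic from $\infty$ to the tip. Instead it controls the \emph{fjords}, the parts of $H_t$ that branch off from this geodesic, and shows that a thin fjord is short. The idea of following a grid of points under the forward flow is taken from Yuan \cite{Yuan}. The distinction between fjords and the passage from the tip to $\infty$ is the distinction between unforced and forced crossings made by Kemppainen and Smirnov \cite{KS}.

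In Section \ref{sectCurve} we prove Theorem \ref{MainThm}. The main step is a deterministic argument that transfers the estimate from the fjords to the geodesic ending at the tip.

In Section \ref{sectEx} we prove Theorem \ref{SharpThm}. With diffusivity at least $8$ the curve is certain to travel to the end of a given fjord, and with diffusivity at most $4$ it can come back out without sealing the fjord off. We repeat this infinitely often in a finite time.

Section \ref{sectKL} deduces Theorem \ref{KLThm}.

\section{Background}\label{sectBG}

\subsection{Some Notation}

We write $B_r(z)$ for the closed disk of radius $r$ about $z$, and $B_r=B_r(0)$. Let $U$ be continuous with $U_0=0$. For $z\in\overline\half$, let $T_z$ be the lifetime of the solution of \eqref{LE}, so that $H_t=\set{z\in\half:T_z>t}$. We say that $z$ is \emph{swallowed} at time $T_z$. Let $K_t=\half\setminus H_t$ and $f_t=g_t^{-1}$. For $z\in H_t$ we put
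\[Z_t(z)=g_t(z)-U_t=X_t(z)+iY_t(z),\qquad \Upsilon_t(z)=\frac{Y_t(z)}{\abs{g_t'(z)}},\qquad S_t(z)=\frac{Y_t(z)}{\abs{Z_t(z)}}.\]
Both $Y_t(z)$ and $\Upsilon_t(z)$ start at $\imag z$ and are nonincreasing. If $T_z<\infty$, then $Y_t(z)\to0$ as $t\uparrow T_z$. The set $\set{z\in H_t: X_t(z)=0}$ is the hyperbolic geodesic from the tip to $\infty$.

The following facts are standard; see Chapters 3 and 4 of \cite{Law}. For $t>0$ the set $\overline{K_t}$ is connected, contains $0$, and lies in $B_{4m}$, where $m=\max\set{\sqrt t,\sup_{s\le t}\abs{U_s}}$. Conversely,
\begin{equation}\label{smallhull}
K_t\subset B_\rho\quad\Longrightarrow\quad 2t\le\rho^2,\qquad \abs{U_t}\le2\rho,\qquad \sup_{z\in H_t}\abs{g_t(z)-z}\le3\rho.
\end{equation}
In particular, for each $T$ there is an $R$ such that
\begin{equation}\label{bounded}
f_t(U_t+w)\in B_R\qquad\text{for all } t\le T \text{ and } w\in\half\cap B_2.
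\end{equation}
The chain driven by $U_{\sigma+t}-U_\sigma$ has hulls $g_\sigma(K_{\sigma+t}\setminus K_\sigma)-U_\sigma$. We call it the \emph{chain shifted by $\sigma$}.

\subsection{Estimates for Conformal Maps and Brownian Motion}

The first lemma is a consequence of the Koebe $1/4$ theorem and the Koebe distortion theorem.

\begin{lemma}\label{Koebe}
Let $z\in H_t$.
\begin{enumerate}
\item $\Upsilon_t(z)/2\le\dist(z,\partial H_t)\le2\Upsilon_t(z)$.
\item If $\Upsilon_t(z)\ge r$ and $\abs{\tilde z-z}\le r/100$, then $\tilde z\in H_t$, $\Upsilon_t(\tilde z)\ge r/2$, and $\abs{Z_t(\tilde z)-Z_t(z)}\le Y_t(z)/10$.
\item If the hyperbolic distance in $H_t$ from $z$ to $w$ is at most $L$, then $\abs{w-z}+\Upsilon_t(w)\le C(L)\,\Upsilon_t(z)$.
\end{enumerate}
\end{lemma}

Let $G_k=\half\cap2^{-k}(\Z+i\Z)$. For $0<r\le1$, let $k(r)$ be the smallest $k$ with $2^{-k}\le r/100$. Then $2^{k(r)}\le200/r$, and every $z$ with $\Upsilon_t(z)\ge r$ is within $r/100$ of a point of $G_{k(r)}$. We call such a point a \emph{grid approximation of $z$ at scale $r$}.

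The complement of $H_t$ is connected and unbounded, so the Beurling estimate \cite[Section 3.8]{Law} gives the next lemma.

\begin{lemma}\label{Beurling}
For each $c>0$ there is a $K<\infty$ such that the following hold for Brownian motion started at $z\in H_t$ and stopped on leaving $H_t$.
\begin{enumerate}
\item Every event of probability at least $c$ contains a path that stays within distance $K\Upsilon_t(z)$ of $z$.
\item If $w\notin H_t$ and the path meets $B_r(w)$ with probability at least $c$, then $\abs{z-w}\le Kr$.
\end{enumerate}
\end{lemma}

We also need a lower bound for a hitting probability.

\begin{lemma}\label{hit}
There is a $c>0$ with the following property. Suppose a continuum $E\subset\overline\half$ meets both $\partial B_r$ and $\partial B_{2r}$, and $r/100\le y\le100r$. Then Brownian motion started at $iy$ and stopped on $\R$ meets $E$ with probability at least $c$.
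\end{lemma}

\begin{proof}
With probability bounded below, the path reaches $B_{r/4}(3ir/2)$. From any point of this disk, it leaves the half-annulus between the two circles through each of the two real segments with probability bounded below. If there were a path of each of these two kinds avoiding $E$, their union would separate the two semicircles in $\overline\half$, which is impossible. So all paths of one of the two kinds meet $E$.
\end{proof}

\subsection{Chains Generated by Curves}

We call a chain \emph{regular on $[0,T]$} if $f_t(U_t+iy)$ converges as $y\downarrow0$, uniformly in $t\in[0,T]$.

\begin{proposition}\label{criterion}
\leavevmode
\begin{enumerate}
\item If a chain is regular on $[0,T]$, then on this interval it is generated by the curve $\gamma(t)=\lim_{y\downarrow0}f_t(U_t+iy)$, and each $f_t$ extends continuously to $\overline\half$.
\item If a chain is generated by a curve $\gamma$ on $[0,\infty)$, then $f_t(U_t+iy)\to\gamma(t)$ as $y\downarrow0$, locally uniformly in $t$.
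\item If a chain is regular on $[0,\sigma]$ and the chain shifted by $\sigma$ is regular on $[0,T]$, then the chain is regular on $[0,\sigma+T]$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first statement is \cite[Theorem 4.1]{RS}. The third follows because $f_\sigma$ is uniformly continuous on bounded subsets of $\overline\half$.

For the second statement, let $t'$ be the first time after $t$ at which
\[\max\set{\sqrt{t'-t},\abs{U_{t'}-U_t}}=y/8,\]
and let $A=g_t(K_{t'}\setminus K_t)-U_t$. Then $A\subset B_{y/2}$, and by \eqref{smallhull} $A$ is not contained in $B_{y/20}$. By Lemma \ref{hit}, Brownian motion started at $iy$ meets $\overline A$ with probability at least $c$. The first point of $\overline A$ that it meets lies in the closure of $\half\cap\partial A$. The map $f_t(U_t+\cdot)$ sends $\half\cap\partial A$ into $\gamma[t,t']$, and it is continuous on $\overline\half$ because $\partial H_t$ is locally connected. Hence Brownian motion started at $f_t(U_t+iy)$ and stopped on leaving $H_t$ meets $\gamma[t,t']$ with probability at least $c$. Lemma \ref{Beurling} now gives
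\[\abs{f_t(U_t+iy)-\gamma(t)}\le K\diam\gamma[t,t+y^2].\qedhere\]
\end{proof}

\subsection{Some Stochastic Calculus}

Let $U$ be admissible and fix $z\in\half$. We omit $t$ and $z$ from the notation and write
\[\xi=\frac{X}{\abs Z^2},\qquad u=\frac1{\abs Z^2},\qquad v=\frac{Y^2}{\abs Z^4}.\]
Thus $1/Z=\xi-i\sqrt v$, $u=\xi^2+v$, $v=S^2u$, and $\real Z^{-2}=u-2v$. Since $dZ=2\,dt/Z-dU$, It\^o's formula gives, for $t<T_z$,
\begin{align}
d\log Y&=-2u\,dt,\qquad\qquad d\log\Upsilon=-4v\,dt,\label{dY}\\
d\log\abs Z&=(2-\kappa/2)(u-2v)\,dt-\xi\,dU,\label{dZ}\\
d\log S&=\bigl[(\kappa/2-4)u+(4-\kappa)v\bigr]dt+\xi\,dU.\label{dS}
\end{align}
The next lemma allows us to absorb the drift of $U$.

\begin{lemma}\label{maximal}
Suppose that $\kappa_t\le b$ for all $t$. Let $\ell$ be a continuous semimartingale on a stochastic interval $[0,\tau)$, with $\ell_0$ deterministic and
\[d\ell=q\,dt+\sigma\,dU-dA,\]
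where $A$ is nondecreasing. If $q+(b+1)\sigma^2/2\le0$, then for every $L>0$,
\[\Prob\set{\sup_{t<\tau}\ \exp\Bigl(\ell_t-\frac12\int_0^t\beta_s^2\,ds\Bigr)\ge L}\le\frac{e^{\ell_0}}L.\]
\end{lemma}

\begin{proof}
We have $q+\sigma\beta+\kappa\sigma^2/2-\beta^2/2\le q+(\kappa+1)\sigma^2/2\le0$. So the process inside the supremum is a nonnegative local supermartingale.
\end{proof}

\section{Estimates for the Loewner Flow}\label{sectFlow}

Throughout this section $U$ is admissible.

\subsection{Diffusivity Below 8}

In this case a single point is enough. The following result is due to Margarint, Shekhar, and Yuan \cite{MSY}, and the proof follows the approach of \cite{Yuan}.

\begin{proposition}\label{below8}
If $\kappa_t\le b<8$ for all $t$, then almost surely the chain is regular on every interval $[0,T]$.
\end{proposition}

\begin{proof}
Let $\theta=(8-b)/18$, $\nu=\theta(8-b)/8$, and $e^\ell=S^\theta Y^{-\nu}\Upsilon$. By \eqref{dY} and \eqref{dS}, in the notation of Lemma \ref{maximal},
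\[q+\frac{b+1}2\sigma^2\le\theta(8-b)\Bigl(-\frac12+\frac14+\frac14\Bigr)u+(4\theta-4)v\le0.\]
For $z\in B_R$ with $R\ge1$ we have $e^{\ell_0}\le R$, and $G_k\cap B_R$ has $O(4^k)$ points. Apply Lemma \ref{maximal} with $L=2^{3k}$ and use the Borel-Cantelli lemma. We find that almost surely, for all $T$ and $R$, there is a $C<\infty$ such that
\[S_t(z)^\theta\,Y_t(z)^{-\nu}\,\Upsilon_t(z)\le C2^{3k}\qquad\text{for all }k\ge0,\ t\le T,\ z\in G_k\cap B_R\cap H_t.\]
Now let $z=f_t(U_t+iy)$ with $y\le1$, and let $r=\min\set{\Upsilon_t(z),1}$. By Lemma \ref{Koebe}, a grid approximation of $z$ at scale $r$ has $S\ge1/2$, $Y\le2y$, and $\Upsilon\ge r/2$. Using \eqref{bounded}, we get $r^4\le C'y^\nu$. Hence $\abs{f_t'(U_t+iy)}\le C''y^{\nu/4-1}$ for all small $y$ and all $t\le T$, and this bound is integrable at $0$.
\end{proof}

\subsection{A Supermartingale for Two Points}

For the rest of the section we assume that
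\begin{equation}\label{above4}
4<a\le\kappa_t\le b<\infty\qquad\text{for all }t.
\end{equation}
Fix distinct points $z,w\in\half$. Unprimed quantities refer to $z$ and primed quantities refer to $w$. Define
\[\Delta=\abs{Z-Z'},\qquad \Phi=\min\set{1,\ \frac{\abs Z}{\abs{Z'}},\ \frac{\abs Z}{\Delta}},\qquad N=\Bigl(\frac{Y'}Y\Bigr)^{\nu}\,\Phi^\theta\,(\Upsilon\Upsilon')^\lambda,\]
where now
\[\theta=\frac{a-4}{8(b+1)},\qquad\nu=\frac{\theta(a-4)}8,\qquad\lambda=3(b+1).\]
The ratio $Y'/Y$ is large when $z$ is much harder to reach from $\infty$ than $w$. The factor $\Phi$ discounts the configurations in which the tip is much closer to $z$ than to $w$.

\begin{proposition}\label{twopoint}
On $[0,T_z\wedge T_w)$, the process $\ell=\log N$ satisfies the hypotheses of Lemma \ref{maximal}.
\end{proposition}

\begin{proof}
Since $d(Z-Z')=-2(Z-Z')\,dt/(ZZ')$, we have
\begin{equation}\label{dDelta}
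d\log\Delta=\bigl(-2\xi\xi'+2\sqrt{vv'}\,\bigr)\,dt.
\end{equation}
The process $\log\Phi$ is the minimum of three continuous semimartingales. By Tanaka's formula, its differential is the differential of one of those attaining the minimum, minus the differential of a nondecreasing process. It is therefore enough to show that
\[I:=q+\frac{b+1}2\sigma^2\le0\]
in each of three cases. In all of them, by \eqref{dY}, the factors of $N$ other than $\Phi^\theta$ contribute $2\nu(u-u')-4\lambda(v+v')$ to $q$ and nothing to $\sigma$.

\smallskip
\emph{Case 1: $\Phi=1$.} Here $\abs Z\ge\abs{Z'}$, so $u\le u'$. Since $\sigma=0$, we have $I\le0$.

\smallskip
\emph{Case 2: $\Phi=\abs Z/\abs{Z'}$.} Here $\abs{Z'}\ge\max\set{\abs Z,\Delta}$, and in particular $u\ge u'$. We claim that
\begin{equation}\label{case2}
(\xi-\xi')^2\le4(u-u')+16(v+v').
\end{equation}
If $\xi\xi'\ge0$, then $(\xi-\xi')^2\le\abs{\xi^2-\xi'^2}\le(u-u')+v+v'$. If $\xi\xi'<0$, then $\Delta\le\abs{Z'}$ gives
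\[\abs Z^2\le2(XX'+YY')\le2Y\abs{Z'},\]
which says that $u'\le4v$. Hence $(\xi-\xi')^2\le4u\le4(u-u')+16v$. This proves \eqref{case2}. By \eqref{dZ}, we have $\sigma=-\theta(\xi-\xi')$ and
\begin{align*}
I={}&\bigl[2\nu-\theta(\kappa/2-2)\bigr](u-u')+\theta(\kappa-4)(v-v')\\
&\qquad+\frac{\theta^2(b+1)}2(\xi-\xi')^2-4\lambda(v+v')\\
\le{}&\Bigl[2\nu-\frac{\theta(a-4)}2+2\theta^2(b+1)\Bigr](u-u')+\bigl[\theta b+8\theta^2(b+1)-4\lambda\bigr](v+v').
\end{align*}
In the last line, the first bracket is zero and the second is negative.

\smallskip
\emph{Case 3: $\Phi=\abs Z/\Delta$.} Here $\Delta\ge\max\set{\abs Z,\abs{Z'}}$, which is equivalent to
\begin{equation}\label{case3a}
XX'+YY'\le\frac12\min\set{\abs Z^2,\abs{Z'}^2}.
\end{equation}
We claim that
\begin{equation}\label{case3}
\xi\xi'\le\frac23(v+v').
\end{equation}
We may assume that $XX'>0$. Multiplying \eqref{case3a} by $uu'$ gives $\xi\xi'\le\frac12\min\set{u,u'}$. It also follows from \eqref{case3a} that the angle between $Z$ and $Z'$ is at least $\pi/3$. These two points lie in the same quadrant, so one of them has $S^2\ge3/4$. Hence $v+v'\ge\frac34\min\set{u,u'}$, and \eqref{case3} follows. By \eqref{dZ} and \eqref{dDelta}, we have $\sigma=-\theta\xi$ and
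\begin{align*}
I&\le2\nu u-\theta(\kappa/2-2)(u-2v)+2\theta\xi\xi'+\frac{\theta^2(b+1)}2u-4\lambda(v+v')\\
&\le\theta(a-4)\Bigl[\frac14-\frac12+\frac1{16}\Bigr]u+\Bigl[\theta b+\frac43\theta-4\lambda\Bigr](v+v')\le0.\qedhere
\end{align*}
\end{proof}

A union bound turns this into a statement about all pairs of points at all times.

\begin{proposition}\label{fjord}
Let $p=(5+2\lambda)/\nu$. Almost surely, for all $T$ and $R$ there is a $C<\infty$ with the following property. If $t\le T$, $0<r\le1$, and $z,w\in H_t\cap B_R$ satisfy
\[\Upsilon_t(z)\ge r,\qquad\Upsilon_t(w)\ge r,\qquad\abs{Z_t(w)}\le2\abs{Z_t(z)},\]
then $Y_t(w)\le Cr^{-p}\,Y_t(z)$.
\end{proposition}

\begin{proof}
Since $\lambda\ge\nu$, the initial value $N_0\le(\imag z)^{\lambda-\nu}(\imag w)^{\lambda+\nu}$ is bounded on $B_{R+1}\times B_{R+1}$. There are $O(16^k)$ pairs of points in $G_k\cap B_{R+1}$. By Proposition \ref{twopoint}, Lemma \ref{maximal}, and the Borel-Cantelli lemma, there is almost surely a $C<\infty$ such that $N_t\le C2^{5k}$ for all $k\ge0$, all $t\le T$, and all distinct pairs in $G_k\cap B_{R+1}\cap H_t$.

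Let $\tilde z$ and $\tilde w$ be grid approximations of $z$ and $w$ at scale $r$. By Lemma \ref{Koebe}, passing to these points changes $Y$ by a factor of at most $2$, keeps $\Upsilon\ge r/2$, and gives $\abs{Z_t(\tilde w)}\le3\abs{Z_t(\tilde z)}$. If $\tilde z=\tilde w$, there is nothing more to prove. Otherwise $\Phi\ge1/4$ for the pair $(\tilde z,\tilde w)$, and so
\[\bigl(Y_t(w)/Y_t(z)\bigr)^\nu\,r^{2\lambda}\le C'r^{-5}.\qedhere\]
\end{proof}

For $z\in H_t$ we define the \emph{fjord segment} $J_t(z)$ and the \emph{branch point} $P_t(z)$ by
\[J_t(z)=\set{f_t\bigl(U_t+X_t(z)+iy\bigr):Y_t(z)\le y\le\abs{Z_t(z)}},\]
\[P_t(z)=f_t\bigl(U_t+i\abs{Z_t(z)}\bigr).\]
Thus $J_t(z)$ is the part of the geodesic from $z$ to $\infty$ that is traversed before this geodesic joins the one from the tip to $\infty$. The upper end of $J_t(z)$ is within hyperbolic distance $1$ of $P_t(z)$. The next result says that thin fjords are short.

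\begin{corollary}\label{short}
Almost surely, for all $T$ and all $\delta>0$ there is an $\epsilon\in(0,1]$ with the following property. If $t\le T$, $\abs{Z_t(z)}\le1$, and $\Upsilon_t\le\epsilon$ on $J_t(z)$, then
\[\abs{P_t(z)-z}\le\delta\qquad\text{and}\qquad\Upsilon_t(P_t(z))\le\delta.\]
\end{corollary}

\begin{proof}
On $J_t(z)$, the value of $\abs{Z_t}$ lies between $\abs{Z_t(z)}$ and $\sqrt2\abs{Z_t(z)}$. By \eqref{bounded}, Proposition \ref{fjord} therefore applies to any two points of $J_t(z)$. Parametrize $J_t(z)$ by $y$ as in its definition. The proposition shows that the set of $y$ for which $\Upsilon_t\ge r$ has measure at most $\log(Cr^{-p})$ with respect to $dy/y$. Euclidean arc length on $J_t(z)$ is $\Upsilon_t\,dy/y$, so the length of $J_t(z)$ is at most
\[\int_0^\epsilon\log(Cr^{-p})\,dr.\]
This tends to $0$ with $\epsilon$. To pass from the upper end of $J_t(z)$ to $P_t(z)$, apply Lemma \ref{Koebe}(3).
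\end{proof}

\subsection{Swallowed Points}

We also need to know what happens to a point that is swallowed without being hit.

\begin{lemma}\label{swallow}
Fix $z\in\half$. Almost surely on the event that $T_z<\infty$ and $\inf_{t<T_z}\Upsilon_t(z)>0$, we have
\[\int_0^{T_z}\frac{Y_t(z)}{\abs{Z_t(z)}^3}\,dt<\infty\qquad\text{and}\qquad\lim_{t\uparrow T_z}S_t(z)=0.\]
\end{lemma}

\begin{proof}
By \eqref{dY}, on this event $\int_0^{T_z}v\,dt<\infty$ and $\int_0^{T_z}u\,dt=\infty$. By \eqref{dS},
\[dS=(\kappa-4)Su\,dt+(4-3\kappa/2)Sv\,dt+S\xi\,dM+S\xi\beta\,dt.\]
Since $S\le1$ and $(S\xi)^2\le v$, the integrals of the last three terms converge as $t\uparrow T_z$. For the third term this is because its quadratic variation is finite, and for the fourth it follows from the Cauchy-Schwarz inequality. The first term is at least $(a-4)Su\,dt$ and $S$ is bounded, so $\int_0^{T_z}Su\,dt<\infty$. This is the first assertion. It follows that $S$ converges, and since $\int_0^{T_z}u\,dt=\infty$, the limit is $0$.
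\end{proof}

\section{Existence of the Curve}\label{sectCurve}

\subsection{Diffusivity Above 4}

In this subsection we assume \eqref{above4}. We fix a sample for which the conclusion of Corollary \ref{short} holds, and for which the conclusion of Lemma \ref{swallow} holds at every point of $\bigcup_kG_k$. The rest of the argument is deterministic.

The first lemma says that when a point $w$ is about to be swallowed, the tip can no longer pass behind it.

\begin{lemma}\label{frozen}
Let $z,w\in H_s$ with $T_w<\infty$, and suppose that
\[\abs{Z_s(z)-Z_s(w)}\le2Y_s(w),\qquad\sup_{s\le t<T_w}S_t(w)\le\frac1{20},\qquad\int_s^{T_w}\frac{Y_t(w)}{\abs{Z_t(w)}^3}\,dt\le\frac1{30}.\]
Then $X_t(z)\ne0$ for all $t\in[s,T_z)$.
\end{lemma}

\begin{proof}
We may assume that $z\ne w$. Use primes for $w$ and let $Q=\abs{Z-Z'}/Y'$. For $t<T_z\wedge T_w$,
\[\frac d{dt}\log Q=\frac2{\abs{Z'}^2}-\real\frac2{ZZ'}=2\real\left[\frac1{Z'}\cdot\frac{Z-\overline{Z'}}{Z\,\overline{Z'}}\right].\]
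As long as $Q\le4$, we have $\abs{Z-\overline{Z'}}\le6Y'$ and $\abs Z\ge\frac45\abs{Z'}$, so the right side is at most $15Y'/\abs{Z'}^3$. It follows that $Q\le2e^{1/2}<4$ on $[s,T_z\wedge T_w)$. On this interval $Y\le5Y'$, so $T_z\le T_w$. Finally, $\abs{X'}\ge19Y'$, so $\abs X\ge15Y'>0$.
\end{proof}

Now consider a point that lies on the geodesic to the tip at time $t$. We show that at each earlier time at which the point is conformally close to the tip, it is close to its branch point in the Euclidean sense.

\begin{lemma}\label{key}
For all $T$ and all $\delta\in(0,1]$ there is a $y_0\in(0,\delta]$ with the following property. If $0\le s\le t\le T$, $z\in H_t$, $X_t(z)=0$, and $\abs{Z_s(z)}\le y_0$, then
\[\abs{P_s(z)-z}\le\delta\qquad\text{and}\qquad\Upsilon_s(P_s(z))\le\delta.\]
\end{lemma}

\begin{proof}
Let $\epsilon$ be as in Corollary \ref{short}, let $R$ be as in \eqref{bounded}, and let $G$ be the finite set $G_{k(\epsilon)}\cap B_{R+1}$. For $w\in G$, let $I_w$ be the interval of times $s\le T$ such that $s<T_w$ and $\Upsilon_s(w)\ge\epsilon/2$.

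We claim that there is a $y_w>0$ such that the last two hypotheses of Lemma \ref{frozen} hold, with $T_w<\infty$, whenever $s\in I_w$ and $Y_s(w)\le y_w$. If $Y_s(w)$ is bounded below on $I_w$, we can choose $y_w$ so that there is no such $s$. Otherwise $T_w\le T$ and $I_w=[0,T_w)$. By Lemma \ref{swallow}, the two hypotheses then hold for all $s$ in some interval $[s_1,T_w)$, and we take $y_w<Y_{s_1}(w)$. This proves the claim. Let $y_0$ be the smaller of $\delta$ and $\frac12\min_{w\in G}y_w$.

Let $s,t,z$ be as in the statement. By Corollary \ref{short}, it is enough to show that $\Upsilon_s\le\epsilon$ on $J_s(z)$. Suppose that $\Upsilon_s>\epsilon$ at some point $f_s(U_s+X_s(z)+iy)$ of $J_s(z)$, and let $w\in G$ be a grid approximation of this point at scale $\epsilon$. By Lemma \ref{Koebe}, $s\in I_w$ and $\abs{Z_s(w)-X_s(z)-iy}\le y/10$. Since $Y_s(z)\le y\le y_0$, we get
\[Y_s(w)\le2y_0\le y_w,\qquad\abs{Z_s(z)-Z_s(w)}\le\frac{11}{10}y\le2Y_s(w).\]
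Lemma \ref{frozen} now gives $X_t(z)\ne0$, which is a contradiction.
\end{proof}

We are ready for the main step.

\begin{proposition}\label{above4curve}
If \eqref{above4} holds, then almost surely the chain is regular on every interval $[0,T]$.
\end{proposition}

\begin{proof}
Fix $T$ and $\delta\in(0,1]$, and let $y_0$ be as in Lemma \ref{key}. Take $t\le T$ and $0<y'<y\le y_0/2$, and put
\[z=f_t(U_t+iy),\qquad z'=f_t(U_t+iy').\]
We will show that $\abs{z-z'}\le C\delta$. Here and below, $C$ is an absolute constant that may change from line to line. Since $\delta$ is arbitrary, this proves the proposition.

For $s\le t$, let $m_s=\abs{Z_s(z)}$ and $m_s'=\abs{Z_s(z')}$. These are positive continuous functions with $m_t=y$ and $m_t'=y'$. Suppose that at some time $s\le t$,
\begin{equation}\label{comparable}
m_s/1000\le m_s'\le m_s\le y_0.
\end{equation}
Then $P_s(z)$ and $P_s(z')$ are at bounded hyperbolic distance in $H_s$, and Lemmas \ref{key} and \ref{Koebe}(3) give $\abs{z-z'}\le C\delta$. So we may assume that \eqref{comparable} never holds.

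Let $\sigma$ be the smallest time such that $m_s\le y_0$ for all $s\in[\sigma,t]$. Since $m_t'<m_t$, continuity shows that
\begin{equation}\label{behind}
m_s'<m_s/1000\le y_0/1000\qquad\text{for }\sigma\le s\le t.
\end{equation}
If $\sigma=0$, then $\abs z=m_0\le\delta$ and $\abs{z'}\le\delta$, and we are done. So we may assume that $m_\sigma=y_0$.

We next construct a barrier close to $z$. Let $\rho=y_0/200$ and consider the half-annulus
\[\set{w\in\half:\rho/2<\abs{w-U_\sigma}<\rho}.\]
The point $z^*=f_\sigma(U_\sigma+3i\rho/4)$ is at bounded hyperbolic distance from $P_\sigma(z)$ in $H_\sigma$. By Lemmas \ref{key} and \ref{Koebe}(3), $\abs{z^*-z}+\Upsilon_\sigma(z^*)\le C\delta$. Brownian motion started at $U_\sigma+3i\rho/4$ leaves the half-annulus through each of its two real segments with a fixed positive probability. By Lemma \ref{Beurling}(1), we can choose one path of each kind whose image under $f_\sigma$ stays within $C\delta$ of $z^*$. Let $E$ be the union of these two paths. It is a continuum in the closed half-annulus, it meets $\R$ in exactly two points, one on each side of $U_\sigma$, and
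\begin{equation}\label{barrier}
f_\sigma(E\cap\half)\subset B_{C\delta}(z).
\end{equation}

For $s\ge\sigma$, let $E_s$ be the image of $E$ under the Loewner flow from time $\sigma$ to time $s$, and let $d_s=\dist(U_s,E_s)$. The set $E_s$ is defined, and $d_s$ is continuous, for as long as $d_s$ stays away from $0$. The two real points of $E_s$ remain on opposite sides of $U_s$. By \eqref{behind}, $d_\sigma\ge\rho/2>2m_\sigma'$. We claim that $d_s=2m_s'$ for some $s\le t$.

If not, then $d_s>2m_s'\ge2y'$ on $[\sigma,t]$, so no point of $E$ is swallowed by time $t$. The closure of $g_\sigma(K_t\setminus K_\sigma)$ is connected, contains $U_\sigma$, and is disjoint from $E$. It is therefore contained in $B_\rho(U_\sigma)$. Applying \eqref{smallhull} to the chain shifted by $\sigma$, we get
\[y=m_t\ge m_\sigma-\abs{g_t(z)-g_\sigma(z)}-\abs{U_t-U_\sigma}\ge y_0-5\rho>y_0/2.\]
This is a contradiction, and the claim follows.

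Let $s$ be the first time at which $d_s=2m_s'$. Brownian motion started at $U_s+im_s'$ meets $E_s\cap\half$ before $\R$ with probability bounded below by an absolute constant. If $E_s$ reaches $\partial B_{4m_s'}(U_s)$, this is Lemma \ref{hit}. If it does not, it holds because $E_s$ separates the starting point from $\partial B_{5m_s'}(U_s)$ in $\half$. By Lemma \ref{Beurling}(1), the set $f_s(E_s\cap\half)=f_\sigma(E\cap\half)$ comes within distance $C\Upsilon_s(P_s(z'))$ of $P_s(z')$. By \eqref{behind} and Lemma \ref{key},
\[\abs{P_s(z')-z'}\le\delta\qquad\text{and}\qquad\Upsilon_s(P_s(z'))\le\delta.\]
Combining this with \eqref{barrier}, we conclude that $\abs{z-z'}\le C\delta$.
\end{proof}

\subsection{Proof of the Main Theorem}

It remains to piece together the two regimes.

\begin{proof}[Proof of Theorem \ref{MainThm}]
For integers $n\ge6$, consider the intervals $[0,8-1/n]$ and $[4+1/n,n]$. Let $\mathcal I$ be the countable collection of all these intervals. For a finite stopping time $\sigma$ and $I\in\mathcal I$, let
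\[\sigma^I=\inf\set{t\ge\sigma:\int_\sigma^t\mathbf 1\set{\kappa_s\notin I}\,ds>0}.\]
Follow the process $U_{\sigma+t}-U_\sigma$ until time $\sigma^I-\sigma$, and then continue it with $\sqrt6$ times an independent Brownian motion. The result is admissible, and its diffusivity has a version with values in $I$. By Proposition \ref{below8} or Proposition \ref{above4curve}, the chain shifted by $\sigma$ is almost surely regular on $[0,T]$ for every finite $T\le\sigma^I-\sigma$.

Let $\tau$ be the supremum of the times $T$ such that the original chain is regular on $[0,T]$. Regularity on $[0,T]$ depends only on $U$ up to time $T$, so $\tau$ is a stopping time. We use the previous paragraph for all $I\in\mathcal I$, all rational $\sigma$, and all $\sigma$ of the form $\tau\wedge n$.

Suppose that $\tau<\infty$. Since $\tau$ is not critical and $\kappa$ is locally bounded, on each side of $\tau$ there is an open interval adjacent to $\tau$ on which $\kappa$ stays in a member of $\mathcal I$. If $\tau>0$, this gives a rational $\sigma<\tau$ and an $I$ with $\sigma^I\ge\tau$. By Proposition \ref{criterion}(3), the chain is then regular on $[0,\tau]$. There is also an $I$ with $\tau^I>\tau$, so the chain is regular on a strictly longer interval. This contradicts the definition of $\tau$. Hence $\tau=\infty$ almost surely, and the theorem follows from Proposition \ref{criterion}(1).
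\end{proof}

The curve has the phases that one expects from $\SLE$.

\begin{proposition}\label{phases}
Let $U$ be admissible. If $\kappa_t\le4$ for all $t$, then $\gamma$ is almost surely simple. If $\kappa_t\ge8$ for all $t$, then almost surely $K_t=\gamma[0,t]\cap\half$ for all $t$.
\end{proposition}

\begin{proof}
By localization, we may assume that $\kappa$ and $\int_0^\infty\beta_t^2\,dt$ are bounded. By Girsanov's theorem, we may also assume that $\beta_t=0$ whenever $\kappa_t\ge3$.

Suppose that $\kappa\le4$, and let $X=g_t(x)-U_t$ for some $x>0$. The drift of $\log X$ is $(2-\kappa/2)X^{-2}-\beta X^{-1}$, which is at least $-\beta^2/2$. A continuous local martingale cannot tend to $-\infty$, so $X$ does not reach $0$. The same is true for $x<0$, and for the chain shifted by any rational time. As in \cite[Section 6]{RS}, this implies that $\gamma$ is simple.

Suppose that $\kappa\ge8$, and fix $z\in\half$. On the event in Lemma \ref{swallow} we have $\log S\to-\infty$ and $\int_0^{T_z}v\,dt<\infty$. By \eqref{dS}, this forces a continuous local martingale to tend to $-\infty$, so the event has probability zero. Thus every rational point of $K_t$ lies on $\gamma[0,t]$. Since $K_t\setminus\gamma[0,t]$ is open, it is empty.
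\end{proof}

\section{A Martingale That Does Not Generate a Curve}\label{sectEx}

In this section we prove Theorem \ref{SharpThm}. Fix $0\le a\le4$ and $b\ge8$.

\subsection{The Construction}

We will choose the diffusivity by watching the boundary points $1$, $2$, and $3$. Let $X^j=g_t(j)-U_t$, and for $j=2,3$ let
\[R^j=\frac{X^1}{X^j},\qquad L^j=\log\frac{X^1}{X^j-X^1},\qquad\text{so that}\qquad R^j=\frac1{1+e^{-L^j}}.\]
It is convenient to use the clock $s$ given by $dt=(X^1)^2\,ds$. If $dU=\sqrt\kappa\,X^1\,dB_s$ for a Brownian motion $B$, then the Loewner equation for the three points is equivalent to
\begin{align}
d\log X^1&=(2-\kappa/2)\,ds-\sqrt\kappa\,dB_s,\label{exX}\\
d\log(X^j-X^1)&=-2R^j\,ds.\label{exD}
\end{align}
Subtracting, we get
\begin{equation}\label{exL}
dL^j=(2+2R^j-\kappa/2)\,ds-\sqrt\kappa\,dB_s.
\end{equation}

We solve these equations from $X^j=j$, alternating between two kinds of phases and starting with an outward one.
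\begin{itemize}
\item In an \emph{outward phase} we take $\kappa=a$, and we stop when $R^3=1/2$.
\item In an \emph{inward phase} we take $\kappa=b$, and we stop when $R^2=1/4$.
\end{itemize}
Since $R^3<R^2$, an inward phase starts with $R^2>1/2$, and every outward phase starts with $R^3<1/2$.

In an outward phase, the drift of $L^3$ is nonnegative, and it is at least $2$ if $a=0$. In an inward phase, the drift of $L^2$ is nonpositive and the noise is nondegenerate. So every phase ends at a finite value of $s$. The coefficients in \eqref{exL} are bounded and $L^3$ changes by at least $\log3$ in each inward phase, so the phases do not accumulate. The solution is therefore defined for all $s\ge0$, and it determines $U_t$ for
\[t<\tau:=\int_0^\infty(X^1)^2\,ds.\]
Let $\Delta=X^3-X^1$, which is decreasing by \eqref{exD}.

\begin{lemma}\label{finitetime}
Almost surely, $\tau<\infty$ and $\Delta\to0$ as $t\uparrow\tau$.
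\end{lemma}

\begin{proof}
In an outward phase $L^3\le0$, so $e^{2L^3}\le e^{L^3}\le2R^3$. By \eqref{exD},
\[dt=e^{2L^3}\Delta^2\,ds\le2R^3\Delta^2\,ds=-\Delta\,d\Delta.\]
Hence the outward phases contribute at most $\Delta_0^2/2=2$ to $\tau$.

Let $s_n$ be the start of the $n$th inward phase, and let $\Delta_n$ be the value of $\Delta$ at $s_n$. At this time $L^3=0$ and $X^1=\Delta_n$. The drift in \eqref{exL} is bounded. So, conditionally on the past, there is probability at least some fixed $c>0$ that $L^3$ stays above $-1$ during $[s_n,s_n+1]$. On this event $R^2>R^3>1/4$ throughout that interval, so the phase does not end in it, and \eqref{exD} gives $\Delta_{n+1}\le e^{-1/2}\Delta_n$. It follows that $\Delta_n$ almost surely tends to $0$ exponentially fast in $n$.

By \eqref{exX} and the inequality $b\ge8$, the $n$th inward phase contributes at most
\[\Delta_n^2\int_0^\infty\exp\bigl(-4r-2\sqrt b\,(B_{s_n+r}-B_{s_n})\bigr)\,dr\le\Delta_n^2\,e^{V_n}\]
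to $\tau$, where
\[V_n=\sup_{r\ge0}\bigl(-2r-2\sqrt b\,(B_{s_n+r}-B_{s_n})\bigr).\]
The $V_n$ all have the same exponential distribution, so $V_n=O(\log n)$ almost surely. The contributions are therefore summable.
\end{proof}

In the original time, $U$ is a continuous local martingale on $[0,\tau)$ with diffusivity in $\set{a,b}$. Its quadratic variation is at most $b\tau$, so it has a limit at $\tau$. We continue it after $\tau$ with $\sqrt a$ times an independent Brownian motion. The result is a continuous martingale on $[0,\infty)$, and its only critical time is $\tau$.

\subsection{Failure of Continuity}

\begin{proof}[Proof of Theorem \ref{SharpThm}]
We have $X^1>0$ on $[0,\tau)$, and at the start of the $n$th inward phase $X^3=2\Delta_n$, which tends to $0$. So the points $1$ and $3$ are both swallowed at time $\tau$.

Suppose that the chain is generated by a curve $\gamma$. A point $x>0$ is swallowed exactly when $\gamma$ first meets $[x,\infty)$, so $\gamma(\tau)\in[3,\infty)$. Let $t_n$ be the end of the $n$th inward phase, let $y_n=X^1_{t_n}$, and let
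\[z_n=f_{t_n}(U_{t_n}+iy_n).\]
Then $t_n\uparrow\tau$, $X^2_{t_n}=4y_n$, and $y_n\le\Delta_n\to0$. By Proposition \ref{criterion}(2), $z_n\to\gamma(\tau)$. In particular, the harmonic measure of $[1,2]$ in $\half$ from $z_n$ tends to $0$.

On the other hand, this harmonic measure is at least the harmonic measure of $[1,2]$ in $H_{t_n}$ from $z_n$. By conformal invariance, the latter is the harmonic measure of $[y_n,4y_n]$ in $\half$ from $iy_n$, which is a positive constant. This contradiction proves the theorem.
\end{proof}

\section{An Application to Multiply Connected Domains}\label{sectKL}

Let $D$ be a chordal standard domain and let $\tilde U$ be continuous. By translating, we may assume that $\tilde U_0=0$. The endpoints of the slits of $D_t$ solve an ordinary differential equation driven by $\tilde U$, and $\zeta$ denotes the lifetime of its solution. For $t<\zeta$, equation \eqref{KL} defines an increasing family of hulls $F_t\subset D$ and conformal maps $h_t:D\setminus F_t\to D_t$; see \cite{CF}. We say that the hulls are generated by a curve $\gamma$ if $\half\setminus F_t$ is the unbounded component of $\half\setminus\gamma[0,t]$ for all $t<\zeta$.

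We compare $h_t$ with the map obtained by ignoring the slits. Let $g_t:\half\setminus F_t\to\half$ be the conformal map with $g_t(z)-z\to0$ as $z\to\infty$, and let $\psi_t=g_t\circ h_t^{-1}$. By the Schwarz reflection principle, $\psi_t$ is conformal in a neighborhood of $\R$. We use the following deterministic result of Chen, Fukushima, and Suzuki \cite{CFS} and Murayama \cite{Mur}. For simple curves, the relation between the two time parametrizations goes back to \cite{Dre}.

\begin{proposition}\label{transfer}
The functions $\psi_t(x)$, $\psi_t'(x)$, $\psi_t''(x)$, and $\dot\psi_t(x)$ exist and are jointly continuous on $[0,\zeta)\times\R$. If $U_t=\psi_t(\tilde U_t)$, then for $t<\zeta$ and $z\in\half\setminus F_t$,
\[\dot g_t(z)=\frac{2\,\psi_t'(\tilde U_t)^2}{g_t(z)-U_t}.\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{KLThm}]
Suppose that $\tilde U$ is admissible on $[0,\zeta)$, with diffusivity $\kappa$ and drift $\beta$, and that it has no critical time there. This covers every solution of \eqref{SKLE}, since in that case $\kappa_t=\alpha(\tilde U_t,D_t)^2$ is continuous and $\beta_t=\mu(\tilde U_t,D_t)$ is locally bounded.

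The map $\psi_t$ is determined by $\tilde U$ up to time $t$. By Proposition \ref{transfer} and It\^o's formula for adapted functions \cite[Exercise IV.3.12]{RY},
\[dU_t=\psi_t'(\tilde U_t)\,d\tilde U_t+\Bigl[\dot\psi_t(\tilde U_t)+\frac{\kappa_t}2\,\psi_t''(\tilde U_t)\Bigr]dt.\]
Reparametrize time by $\int_0^t\psi_s'(\tilde U_s)^2\,ds$. The integrand is continuous and positive. In the new time, $g$ solves \eqref{LE} with driving function $U$. The diffusivity of $U$ is $\kappa$, evaluated at the corresponding old time. The drift of $U$ is
\[\frac{\psi'\beta+\dot\psi+\kappa\psi''/2}{(\psi')^2},\]
which is square integrable on each compact time interval before the lifetime.

Let $\zeta_n<\zeta$ be bounded stopping times increasing to $\zeta$. Stop $U$ at the time corresponding to $\zeta_n$, and continue it with an independent Brownian motion. The result is admissible and has no critical time. By Theorem \ref{MainThm}, the hulls $F_t$ are almost surely generated by a curve on $[0,\zeta_n]$. By Proposition \ref{criterion}, these curves agree for different $n$, and the theorem follows on letting $n\to\infty$.
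\end{proof}

Since the reduction does not change the diffusivity, Proposition \ref{phases} carries over as well. A stochastic Komatu-Loewner evolution is a simple curve if $\alpha^2\le4$ everywhere, and its curve fills its hulls if $\alpha^2\ge8$ everywhere.

\end{document}
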